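\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[centering,vscale=0.75,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bE}{\mathbb E}
\newcommand{\bL}{\mathbb L}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cA}{\mathcal A}
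\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\btau}{{\boldsymbol\tau}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Non-archimedean spine counts]{Non-archimedean spine counts are punctured Gromov-Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hinault and Yu expressed non-archimedean cylinder counts in an affine log Calabi-Yau variety as sums of logarithmic Gromov-Witten invariants, when the boundary supports a nef divisor. We extend their formula to virtual counts of rational curves with any number of legs and of boundary circles, with no affineness or minimal model assumption. It follows that the mirror algebras of Keel-White-Yu and Gross-Siebert agree for semi-positive pairs admitting a canonical wall structure, including maximal degenerations of compact Calabi-Yau varieties. We also prove that the nef divisor cannot be dispensed with. In every dimension at least four, there is an affine log Calabi-Yau variety with a minimal compactification for which a non-archimedean count is $0$ and the corresponding logarithmic count is $-1$.
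\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
We compare two constructions of the mirror of a log Calabi-Yau pair $(X,D)$. Both produce an algebra with a basis of theta functions, indexed by the integer points of the essential skeleton of $U=X\setminus D$. For Keel-Yu \cite{KY} and Keel-White-Yu \cite{KWY}, the structure constants count non-archimedean disks which meet $D$ only at marked points, and whose boundary satisfies a \emph{tail condition}. These counts are virtual when $U$ contains complete rational curves, as is typical for degenerations of compact Calabi-Yau varieties. For Gross-Siebert \cite{GS1,GS2}, the structure constants are punctured Gromov-Witten invariants \cite{ACGS2}, and the curves may have components inside $D$. The two algebras have been expected to agree whenever both are defined, see \cite[\S1]{KWY} and \cite[Remark 1.3(3)]{Joh}.

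The comparisons in the literature concern affine $U$. They assume \emph{semi-positivity}, meaning that $D$ is the support of an effective nef divisor. Johnston \cite{Joh} identified the constant terms of products of Gross-Siebert theta functions with naive counts of closed curves, and deduced that the two algebras agree when $U$ contains a dense torus. Budur \cite{Bud} used Johnston's theorem to identify a specialization of the Gross-Siebert algebra with his loop algebra, when the latter is smooth. Hinault and Yu \cite[Theorem 1.1]{HY} refined the comparison by fixing the \emph{spine}, that is, the tropicalization of the convex hull of the marked points. Their theorem treats cylinders, which are closed rational curves with two contact points and one interior marked point. For surfaces, where curves with boundary can be extended to closed curves, they deduce that the scattering diagrams and the mirror algebras agree. In \cite[\S1.3]{HY} they propose three generalizations: more legs, curves with boundary, and virtual classes.

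We prove these three generalizations together. We then show that the comparison is false without semi-positivity, already for cylinders in an affine variety containing a dense torus.

\subsection{Main results}

\subsubsection{Spine counts are punctured invariants}
Let $X$ be smooth of dimension $d$ and projective over an affine variety. Let $D$ be an snc divisor such that $K_X+D$ is numerically equivalent to an effective integral divisor supported on $D$ (Assumption \ref{ass:CY}). We consider spines $S$ with $n\geq3$ legs (Definition \ref{def:spine}). Each leg records either a marked point with its contact order, or a boundary circle. For a curve class $A$, let $N(S,A)$ be the virtual number of analytic curves with spine $S$ and class $A$ which satisfy the tail conditions, have a given domain, and pass through a given point. On the logarithmic side, let $\cT(S,A)$ be the set of decorated types of punctured maps of class $A$ and dimension $d+n-3$ which realize $S$. Each of them has a punctured invariant $N_\btau$ and a lattice index $k_\tau$, see \eqref{eq:log-count}.

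\begin{theorem}[Main comparison, Theorem \ref{thm:main}]\label{thm:intro-main}
Assume that $(X,D)$ is semi-positive, and let $S$ be a generic spine. Then the moduli stack of these analytic curves is the analytification of a proper Deligne-Mumford stack, and
\[N(S,A)=\sum_{\btau\in\cT(S,A)}k_\tau N_\btau.\]
\end{theorem}

The theorem of Hinault and Yu is the case where $U$ is affine, $n=3$ and there is no boundary. We do not need their assumptions on minimal models, Kodaira dimension, almost minimality, or connectedness of the essential boundary. If $X$ is a degeneration over an affine curve and $D$ is the reduced special fiber, then semi-positivity is automatic.

As in \cite{GS2,Joh,HY}, we degenerate the point constraint to a $0$-stratum of $D$. The new difficulty is that a curve with boundary is not an algebraic curve in $X$. We observe that, modulo any power of the uniformizer, the tail condition is a modification of a torus torsor at one point of a closed curve. On the special fiber, the same modification is a puncture. This gives a formal moduli space which interpolates between the two theories. We algebraize it by constructing a finite map to a space of ordinary stable maps to projective space.

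\subsubsection{Comparison of mirror algebras}

\begin{corollary}[Corollary \ref{cor:mirror}]\label{cor:intro-mirror}
Let $(X,D)$ be semi-positive. Assume that the mirror algebra of \cite{KWY} and the canonical wall structure of \cite{GS2} are defined. Then the non-archimedean and logarithmic mirror algebras have the same structure constants.
\end{corollary}

This holds in every dimension, and includes maximal degenerations of compact Calabi-Yau varieties over a curve.

\subsubsection{Necessity of semi-positivity}

\begin{theorem}[Theorem \ref{thm:example}]\label{thm:intro-example}
Let $d\geq4$, and let
\[U=\bigl\{(g,r)\in \mathrm{SL}_2\times\bA^1 \bigm| r(g_{11}g_{22}+g_{12}g_{21})\neq1\bigr\}\times\Gm^{d-4}.\]
This affine variety has an snc compactification $(X,D)$ with $K_X+D=0$, satisfying all the assumptions of \cite{HY} except semi-positivity, with the following properties.
\begin{enumerate}[wide]
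\item There are a class $A$ and a generic spine $S$, with three legs and no boundary, such that $N(S,A)=0$ and $\sum_\btau k_\tau N_\btau<0$.
\item There are integer points $P_1,P_2$ of the skeleton such that the coefficient of $\theta_0$ in $\theta_{P_1}\theta_{P_2}$ is $-z^A$ in the Gross-Siebert algebra of $(X,D)$. This coefficient is $0$ in the non-archimedean algebra, and in the Gross-Siebert algebra of every semi-positive compactification of $U$.
\end{enumerate}
\end{theorem}

So the expected equality of the two algebras, with their theta bases, fails in general. Moreover, the Gross-Siebert structure constants of an affine variety can be negative, and depend on the compactification even after setting every $z^A$ equal to $1$.

\subsection{Future directions}
The following questions are not settled here.
\begin{enumerate}[wide]
\item Affine surfaces are always semi-positive. We do not know whether the comparison needs semi-positivity for affine threefolds.
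\item We treat algebraic pairs only, whereas \cite{KWY} also allows formal ones.
\item In Corollary \ref{cor:intro-mirror}, the hypotheses of \cite{GS2} serve only to quote formula \eqref{eq:GS}. It would be good to remove them.
\end{enumerate}

\section{Non-archimedean and logarithmic spine counts}\label{sec:counts}

We fix the setting in \S\ref{subsec:pairs}, and define the two counts in \S\ref{subsec:log} and \S\ref{subsec:an}. The tropical input to the comparison is proved in \S\ref{subsec:rigidity}.

\subsection{Log Calabi-Yau pairs}\label{subsec:pairs}
Let $\Bbbk$ be an algebraically closed field of characteristic $0$. The first assumption below is in force throughout. The second is used only where stated.

\begin{assumption}\label{ass:CY}
$X$ is a connected smooth $\Bbbk$-variety of dimension $d\geq1$, projective over an affine variety. $D=\sum_{i\in I}D_i$ is an snc divisor, and every nonempty intersection of its components is connected. We fix integers $a_i\geq0$ with $K_X+D\equiv\sum a_iD_i$.
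\end{assumption}

\begin{assumption}[Semi-positivity]\label{ass:nef}
There is a divisor $F=\sum b_iD_i$, with all $b_i>0$, which has nonnegative degree on every proper curve in $X$.
\end{assumption}

We read the semi-positivity assumption of \cite{HY} in this sense, which is that of \cite{Joh}. Curve classes are numerical classes of proper curves.

Let $\Sigma\subset\bR^I$ be the cone complex of $(X,D)$, with rays $D_i^*$. A component $D_i$ is \emph{essential} if $a_i=0$. The essential components span a subcomplex $\Sigma^\ess$. We write $u\mapsto\bar u$ for the projection which sets the other coordinates to zero. By a \emph{maximal cone} we mean a $d$-dimensional cone $\sigma$ of $\Sigma^\ess$. It has a lattice $\Lambda_\sigma$ and corresponds to a point $x_\sigma\in X$. We choose formal coordinates $x_{\sigma,i}$ at $x_\sigma$ which define the divisors $D_i$ through that point, and we write $i\in\sigma$ for their indices.

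Let $k$ be a finite extension of $\Bbbk(\!(t)\!)$, which we enlarge when needed. Let $R$ be its ring of integers, $\varpi$ a uniformizer, and $R_m=R/\varpi^{m+1}$. Let $\widehat X_\eta\subset X_k^\an$ be the generic fiber of the $\varpi$-adic completion of $X_R$. The valuations of local equations of the essential components define a map $\rho\colon\widehat X_\eta\cap U_k^\an\to\Sigma^\ess$.

\subsection{Spines and logarithmic counts}\label{subsec:log}
Fix a curve class $A$, a set $J=J_\infty\sqcup J_\partial$ with $n\geq3$ elements, and an element $0\in J_\infty$.

\begin{definition}[Spine]\label{def:spine}
Let $\Gamma$ be a trivalent metric tree with infinite legs $L_j$, $j\in J$, and let $v_j$ be the vertex of $L_j$. The legs indexed by $J_\partial$ are the \emph{boundary legs}. Let $\Gamma^\circ$ be the complement of the open boundary legs. A \emph{spine} $S$ consists of such a tree, a continuous piecewise affine map $h\colon\Gamma^\circ\to\Sigma^\ess$ with integer slopes, and vectors $u_j\in\bZ^I$, such that:
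\begin{enumerate}[wide]
\item for $j\in J_\infty$, the slope of $h$ at infinity on $L_j$ is $u_j$, and $h$ is constant on $L_0$;
\item for $j\in J_\partial\cup\{0\}$, the point $h(v_j)$ is interior to a maximal cone $\sigma_j$, and $u_j\in\Lambda_{\sigma_j}$.
\end{enumerate}
The edge lengths of $\Gamma$ and the point $h(v_0)$ form the \emph{base point} $b(S)\in\kappa:=\bR_{\geq0}^{n-3}\times\sigma_0$.
\end{definition}

A leg of finite length is encoded by attaching a contracted leg and a boundary leg to its endpoint, as in the definition of structure constants in \cite[\S1]{KWY}.

We use the language of \cite{ACGS2}. For a realizable type $\tau$ of genus $0$ with graph $G$, we also denote by $\tau$ its cone of tropical maps, and by $\Lambda_\tau$ the lattice of this cone. The position $h_v$ of a vertex and the length $\ell_e$ of an edge are linear maps on $\Lambda_\tau\otimes\bR$. Let $G^s\subset G$ be the convex hull of the legs. The components of its complement are the \emph{twigs}. If $\tau$ is the type of a punctured map to $X$ whose components have classes $A_v$, then the slopes of the edges and legs leaving $v$ satisfy
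\begin{equation}\label{eq:balancing}
\sum_{e\ni v}u_{e,i}=D_i\cdot A_v\qquad(i\in I),
\end{equation}
see \cite[Corollary 1.14]{GS1}.

We call $\tau$ \emph{adapted} if its legs have contact orders $u_j$, the vertex carrying the $j$-th leg has cone $\sigma_j$ for $j\in J_\partial\cup\{0\}$, and $G^s$ is a subdivision of the combinatorial tree $\Gamma$. The lengths of the paths between trivalent vertices of $G^s$ and the position of the leg $0$ then define a linear map
\[\Phi\colon\tau\longrightarrow\kappa.\]
An adapted type is \emph{geometric} if it is the type of a stable punctured map of class $A$. There are finitely many geometric types. Indeed, such maps land in the projective fiber of $X$ through $x_{\sigma_0}$, so there are finitely many trees and classes $A_v$, and these determine the slopes by \eqref{eq:balancing}.

\begin{definition}[Generic spine]
The spine $S$ is \emph{generic} if $b(S)$ is rational, and every face $\omega$ of a geometric type with $b(S)\in\Phi(\omega)$ satisfies $\dim\Phi(\omega)=\dim\kappa$.
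\end{definition}

The second condition holds when $b(S)$ avoids finitely many hyperplanes.

A tropical map of adapted type \emph{has spine $S$} if its boundary legs are attached to trivalent vertices of $G^s$, and its restriction to the rest of $G^s$ is $h$. Let $\cT(S,A)$ be the set of isomorphism classes of decorated adapted types $\btau$ of total class $A$, with $\dim\tau=\dim\Phi(\tau)=d+n-3$, such that some tropical map of type $\tau$ has spine $S$. The space $\cM(X,\btau)$ of stable punctured maps marked by $\btau$ is proper by \cite[Theorem A]{ACGS2}, because the curves stay in one projective fiber. It has virtual dimension $0$, and we set
\begin{equation}\label{eq:log-count}
N_\btau=\frac{\deg[\cM(X,\btau)]^\vir}{|\Aut(\btau)|},\qquad k_\tau=\bigl[\bZ^{n-3}\oplus\Lambda_{\sigma_0}:\Phi(\Lambda_\tau)\bigr].
\end{equation}
The space $\cM(X,\btau)$ is empty unless $\tau$ is a face of a geometric type.

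\subsection{Non-archimedean counts}\label{subsec:an}
Let $S$ be generic. Choose a point $y=(C_y,y_0)\in(M_{0,n}\times U)(k)$ over $b(S)$. This means that $\rho(y_0)=h(v_0)$, and that $\Gamma$ is the convex hull of the marked points $p_j$ in $C_y^\an$. Consider the retraction of $C_y^\an$ onto $\Gamma$, with the legs closed at infinity. The \emph{body} is the preimage of the closure of $\Gamma^\circ$. For $j\in J_\partial$, the \emph{end} $\bE_j$ is the preimage of $L_j$. It meets the body in the preimage $\bS_j$ of $v_j$. Let $w_j$ be a rational function on $C_y$ with divisor $p_j-p_0$, normalized by $|w_j(v_j)|=1$.

\begin{definition}\label{def:analytic}
Let $M(S,A)_y$ be the following stack on $k$-affinoid spaces. An object over $W$ is a prestable $n$-pointed curve $C\to W$ with stabilization $C_y\times W$, isomorphic to it over the ends, together with a map $f\colon\bB\to\widehat X_\eta$ defined on the preimage $\bB\subset C$ of the body. We require:
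\begin{enumerate}[wide]
\item $f^*D_i=\sum_{j\in J_\infty}u_{j,i}\,p_j$ for all $i$, and $f(p_0)=y_0$.
\item (Tail condition) For $j\in J_\partial$, the map $f$ sends $\bS_j\times W$ into $\rho^{-1}(h(v_j))$. For $i\in\sigma_j$, the function $w_j^{-u_{j,i}}f^*x_{\sigma_j,i}$ extends to a unit on $\bE_j\times W$.
\item Over each rigid point of $W$, the map $f$ contracts no unstable component, has class $A$, and satisfies $\rho\circ f|_{\Gamma^\circ}=h$.
\end{enumerate}
The class of $f$ is computed by extending $f$ to a semistable formal model of $\bB$, and pushing forward the proper components of the special fiber.
\end{definition}

Condition (2) says that $f$ continues over $\bE_j$ into a toric variety, glued to $\widehat X_\eta$ along an affinoid torus, with contact order $u_j$ at $p_j$. This is the boundary condition of \cite{KWY}. The log tangent bundle of the glued target pulls back to a vector bundle $\cV$ on $C$. It is obtained from $f^*T_X^{\log}$ on $\bB$ and trivial bundles on the ends, using the frames $x_{\sigma_j,i}\,\partial/\partial x_{\sigma_j,i}$. The natural obstruction theory of $M(S,A)_y$, relative to the stack $\fN^\circ$ of prestable curves with stabilization $C_y$, is $(R\pi_*\cV(-p_0))^\vee$.

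We will show that, under Assumption \ref{ass:nef}, $M(S,A)_y$ is the analytification of a proper Deligne-Mumford stack. By GAGA the obstruction theory is then algebraic too, and we define
\begin{equation}\label{eq:an-count}
N(S,A)=\deg[M(S,A)_y]^\vir
\end{equation}
using the virtual class of \cite{BF}. We set $N(S,A)=0$ whenever the stack is empty.

\begin{remark}\label{rem:conventions}
The virtual counts of \cite{KWY} use the class of Porta-Yu \cite{PY}, which is the rigid analytic version of Khan's construction \cite{Kha}. It has the same degree as \eqref{eq:an-count}. Indeed, the derived structure is algebraic by GAGA applied to its Postnikov tower, the operations defining the class commute with analytification \cite[\S4.6]{AGV}, and in the algebraic setting Khan's class is that of \cite{BF}. In the situation of \cite{HY}, $M(S,A)_y$ is a fiber of the \'etale evaluation map whose degree is the cylinder count. A transverse cylinder spine can be made generic by a small deformation, which does not change this count.
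\end{remark}

\subsection{Rigidity of generic spines}\label{subsec:rigidity}
The first step of the next proof adapts the argument of \cite[Lemma 2.5]{GS2}. The use of the nef divisor in the last step is due to Johnston \cite{Joh}.

\begin{lemma}\label{lem:rigidity}
Let $\tau$ be a geometric type with $\dim\Phi(\tau)=\dim\kappa$, and let $K\subset\Lambda_\tau\otimes\bR$ be the kernel of $\Phi$. For a vertex $v$, let $H_v$ be the image of the linear map $\bar h_v$.
\begin{enumerate}[wide]
\item The tree $G^s$ maps to $\Sigma^\ess$. A vertex $v$ of $G^s$ is trivalent in $G^s$ if and only if $\dim H_v=d$, and in this case no twig is attached to it.
\item The length of every edge of $G^s$ vanishes on $K$.
\item Under Assumption \ref{ass:nef}, $h_v$ vanishes on $\tau\cap K$ for every vertex $v$ of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} Call an edge or leg $e$ at $v$ \emph{free} if $\bar u_e\neq0$ and $H_v+\bR\bar u_e$ has dimension $d$. This does not depend on the endpoint $v$. The cone $\sigma$ of a free edge has $d$ essential rays, so it is a maximal cone. We claim that if $e$ is free, then there is another free edge or leg at $v$. Since $\dim H_v\geq d-1$, the cone of $v$ is either $\sigma$ or a facet $\sigma'$ of $\sigma$.

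In the first case the component $C_v$ is contracted, so the slopes at $v$ sum to zero. If $\dim H_v=d$, some other slope is nonzero. If $\dim H_v=d-1$, some other slope lies outside $H_v$. Either way we find another free edge or leg.

In the second case $H_v$ is the span of $\sigma'$. For $i\notin\sigma'$, all terms on the left of \eqref{eq:balancing} are nonnegative. For the index $i\in\sigma\setminus\sigma'$, the term of $e$ is positive. So $C_v$ dominates the stratum $X_{\sigma'}$, which is therefore $\bP^1$. Adjunction gives
\[\sum_{i'\notin\sigma'}(1-a_{i'})\,D_{i'}\cdot X_{\sigma'}=2.\]
Each intersection number is $0$ or $1$, and the $a_{i'}$ are integers. So $X_{\sigma'}$ meets a second essential divisor $D_{i'}$ with $i'\notin\sigma$. By \eqref{eq:balancing}, some $e'$ at $v$ has $u_{e',i'}>0$, and this $e'$ is free. The claim follows. As $G$ is a finite tree, it implies that all free edges lie in $G^s$.

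\emph{Step 2.} Let $v\in G^s$ have $\dim H_v=d$. A twig edge at $v$ is not free, so it has slope $0$, and its other endpoint has the same position as $v$. Continuing, we find that the whole twig is contracted to a point of $X$. This contradicts stability. So no twig is attached to $v$. Since $C_v$ is contracted, $v$ is trivalent. This applies in particular to the vertex $v_0$ carrying the leg $0$.

\emph{Step 3.} Let $V\subset\Lambda_\tau\otimes\bR$ be the subspace where the $n-3$ length coordinates of $\Phi$ vanish. Then $K$ has codimension $d$ in $V$, and is the kernel of $\bar h_{v_0}|_V$. We move outward from $v_0$. Let $v$ be a trivalent vertex such that $\bar h_v|_V$ has kernel $K$. Follow a path $v=v^0,e_1,v^1,e_2,\dots$ in $G^s$ up to the next trivalent vertex, or up to a leg. Put $\lambda_m=\ell_{e_1}+\dots+\ell_{e_m}$, and define on $V$ the linear maps
\[g_m=\bar h_{v^{m-1}}-\lambda_{m-1}\bar u_{e_m}.\]
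If $e_m$ is not a leg, then also $g_m=\bar h_{v^m}-\lambda_m\bar u_{e_m}$. We prove by induction that $\ker g_m=K$. This holds for $m=1$. Assume it for some $m$. Then $g_m$ has rank $d$, so $e_m$ lies in a maximal cone.

If $v^m$ is trivalent, then $\lambda_m$ vanishes on $V$. So $\bar h_{v^m}|_V=g_m$ has kernel $K$ and rank $d$, and we start again from $v^m$.

If $v^m$ is bivalent, then $\dim H_{v^m}<d$ by Step 2. So $\dim H_{v^m}=d-1$ and $\bar u_{e_m}\notin H_{v^m}$. It follows that $K$ is the common kernel of $\bar h_{v^m}$ and $\lambda_m$ on $V$. The edge $e_m$ is free, so $e_{m+1}$ is free by Step 1. Thus $\bar u_{e_{m+1}}\notin H_{v^m}$, and $\ker g_{m+1}$ is the same common kernel.

In both cases $\lambda_m$ vanishes on $K$. This proves (1) and (2).

\emph{Step 4.} Take a point of $\tau\cap K$. By (2), it sends all vertices of $G^s$ to the origin. Regard $F$ as a linear function on $\bR^I$. Let $e$ be a twig edge, oriented away from $G^s$. Summing \eqref{eq:balancing} over the vertices $v$ beyond $e$ gives $-F(u_e)=\sum F\cdot A_v\geq0$. So $F$ does not increase along twigs. Since $F$ is positive on $\Sigma\setminus0$, we obtain (3).
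\end{proof}

\begin{corollary}\label{cor:constant}
Let $S$ be generic, and let $\tau$ be a geometric type with $b(S)\in\Phi(\tau)$. On the polyhedron $\tau\cap\Phi^{-1}(b(S))$, the lengths of the edges of $G^s$ are constant and positive, and the positions of the vertices of $G^s$ are constant.
\end{corollary}

\begin{proof}
By genericity, Lemma \ref{lem:rigidity} applies. So each of these lengths is a nonzero linear form in $\Phi$. If it vanished at $b(S)$, then $b(S)$ would lie in the image of a face which $\Phi$ maps into a hyperplane. The positions are determined by the lengths and by $h(v_0)$.
\end{proof}

\section{Comparison of spine counts}\label{sec:comparison}

We fix a generic spine $S$, write $b=b(S)$, and choose $y$ over $b$. We construct a formal moduli space in \S\ref{subsec:formal}, compute the virtual degree of its special fiber in \S\ref{subsec:special}, and algebraize it in \S\ref{subsec:algebraization}. Semi-positivity enters only in \S\ref{subsec:generic}, where we identify the generic fiber.

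\subsection{Construction of the formal moduli space}\label{subsec:formal}
Let $\cA\subset[\bA^I/\Gm^I]$ be the Artin fan of $X$. A map to $\cA$ has underlying line bundles with sections $(\cL_i,s_i)$. Let $\fM$ be the stack of basic prestable log maps of genus $0$ to $\cA$, with contact order $u_j$ for $j\in J_\infty$ and contact order \emph{zero} for $j\in J_\partial$. A similar replacement of punctures by ordinary markings is used in \cite{BNR}. The cone of a type does not depend on the slopes of its boundary legs, so the geometric types and their faces define strata of $\fM$. We replace $\fM$ by the union of these strata, which is open and of finite type.

The stack $\fM$ is log \'etale over the stack $\fM_{0,n}$ of prestable curves \cite{AW}. The stabilization map $\fM_{0,n}\to\overline M_{0,n}$ is log smooth, because in smooth charts it is a forgetful map $\overline M_{0,n+m}\to\overline M_{0,n}$. As $\cA$ is log \'etale over $\Bbbk$, stabilization and evaluation at $p_0$ give a log smooth map $\fM\to\overline M_{0,n}\times\cA$.

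Give $\Spec R$ its standard log structure. The point $y$ extends to a log map $\Spec R\to\overline M_{0,n}\times X$, and we put
\[\fN=\fM\times^{\mathrm{fs}}_{\overline M_{0,n}\times\cA}\Spec R,\qquad \fN_m=\fN\otimes_RR_m.\]
The stack $\fN$ is log smooth over $R$, hence flat, of relative dimension $0$. It is finite over the ordinary fiber product. The types of points of $\fN_0$ are those whose interior meets $\Phi^{-1}(b)$, and generization corresponds to passing to a face. By Corollary \ref{cor:constant}, the points whose tropical maps over $b$ have spine $S$ form an open and closed substack $\fN_m(S)\subset\fN_m$.

\begin{construction}[Modified target]\label{con:target}
Let $W\to\fN_m(S)$ be a morphism from a scheme, with curve $C\to W$. Put $X_C=C\times_\cA X$, which is smooth and separated over $C$. Let $j\in J_\partial$. On a neighborhood $C_j$ of $p_j$, the sections $s_i$ with $i\in\sigma_j$ are nilpotent. So $X_C|_{C_j}$ maps to an infinitesimal neighborhood of $x_{\sigma_j}$. The formal coordinates identify $X_C|_{C_j}$ with the $\Gm^d$-torsor of frames $(e_i)$ of the bundles $\cL_i$, $i\in\sigma_j$, by the rule $x_{\sigma_j,i}=s_i/e_i$.

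Let $C^*$ be the complement of the points $p_j$, $j\in J_\partial$. We define $Z\to C$ by gluing $X_C|_{C^*}$, over each $C_j\setminus p_j$, to the torsor of frames of the bundles $\cL_i(u_{j,i}\,p_j)$ on $C_j$. Then $Z\to C$ is smooth, separated and of finite type. A section of $Z$ gives a map $f\colon C^*\to X$. If $w$ is a local equation of $p_j$, then near $p_j$ we have
\begin{equation}\label{eq:tail}
f^*x_{\sigma_j,i}=w^{u_{j,i}}\,s_i/e_i',\qquad\text{with $e'_i$ a frame of $\cL_i$ at $p_j$.}
\end{equation}
\end{construction}

On a geometric fiber, $f$ is constant near the removed points, so it extends to a map $\bar f\colon C\to X$. Let $\cP_m$ be the stack over $\fN_m(S)$ of sections of $Z$ which take the value $y_0$ at $p_0$, and for which every $\bar f$ is stable of class $A$. It is open in a fiber of a space of sections. So it is algebraic and locally of finite type, and $\cP_m=\cP_{m+1}\otimes R_m$. Let $\cV_m$ be the pullback of $T_{Z/C}$ by the universal section. The standard construction for spaces of sections (\cite[\S6]{BF}, \cite[\S4]{ACGS2}) gives perfect obstruction theories
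\[\phi_m\colon(R\pi_*\cV_m(-p_0))^\vee\longrightarrow\bL_m,\]
compatible as $m$ varies. Here $\bL_m$ is the cotangent complex of $\cP_m\to\fN_m$, truncated to degrees $\geq-1$. Their rank is $-(K_X+D)\cdot A$. This is zero by \eqref{eq:balancing}, since the $u_j$ have only essential coordinates.

\subsection{Description of the special fiber}\label{subsec:special}
The following computation is modeled on the decomposition formula of \cite{ACGS1}. The generic points of $\fN_0$ have types $\tau$ whose interior meets $\Phi^{-1}(b)$ in a single point. By genericity, $\Phi$ is an isomorphism of vector spaces for these types. We enlarge $k$ so that these finitely many points have coordinates in the value group of $k$.

\begin{proposition}\label{prop:special}
The stack $\cP_0$ is a proper Deligne-Mumford stack, and
\[\deg\phi_0^![\fN_0]=\sum_{\btau\in\cT(S,A)}k_\tau N_\btau.\]
\end{proposition}

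\begin{proof}
Let $\tau$ be the type of a generic point of $\fN_0(S)$. Let $\fM(\tau)$ be the stack of objects of $\fM$ marked by $\tau$. It is reduced, and finite of degree $|\Aut(\tau)|$ over the closure of the stratum of $\tau$, see \cite[\S3.5]{ACGS2}. Put $\fM^\ev(\tau)=\fM(\tau)\times_\cA X$, using the point $p_0$.

For a marked family, the sections $s_i$ with $i\in\sigma_j$ vanish identically near $p_j$, $j\in J_\partial$. Multiply the corresponding sections of the log structure of $C$ by the $u_{j,i}$-th power of a local equation of $p_j$. The result is a punctured map to $\cA$ with contact order $u_j$, whose line bundles near $p_j$ are $\cL_i(u_{j,i}\,p_j)$. The operation is invertible and does not change basic monoids. So it identifies $\fM(\tau)$ with an open substack of the stack of punctured maps to $\cA$ marked by $\tau$. For the new map we have $Z=C\times_\cA X$. Hence the sections of $Z$ are its lifts to punctured maps to $X$.

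Let $\fN(\tau)$ be the reduction of $\fN_0\times_\fM\fM(\tau)$. It lies over $\fN_0(S)$ by Corollary \ref{cor:constant}. Let $\cM(X,\tau,A)$ be the stack of $\tau$-marked stable punctured maps of class $A$. All its points have geometric types, so it maps to $\fM^\ev(\tau)$. We have shown that
\begin{equation}\label{eq:cartesian}
\cP_0\times_{\fN_0}\fN(\tau)\simeq\cM(X,\tau,A)\times_{\fM^\ev(\tau)}\fN(\tau).
\end{equation}
The two sides are the same space of sections, with the same obstruction theory. The right side is a proper Deligne-Mumford stack, since $\fN(\tau)\to\fM^\ev(\tau)$ is finite. As $\tau$ varies, the left sides form a finite surjective cover of $\cP_0$. This proves the first assertion.

We compute the degree of $\fN(\tau)\to\fM^\ev(\tau)$. Put $P=\bN^{d+n-3}$, and let $Q$ be the basic monoid of $\tau$. Then $P^{\mathrm{gp}}$ has index $k_\tau$ in $Q^{\mathrm{gp}}$. The homomorphism $P\to\bN$ given by $y$ extends to $Q$, by our choice of $k$. So the saturated pushout of $Q\leftarrow P\to\bN$ is $\bN\oplus Q^{\mathrm{gp}}/P^{\mathrm{gp}}$. Over a geometric point of type $\tau$, the fs fiber product therefore has $k_\tau$ points. At these points $\fN\to\Spec R$ is strict, hence smooth. Thus $\fN_0$ is generically reduced, and the degree is $k_\tau$.

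It follows that $[\fN_0(S)]$ is the pushforward of $\sum_\tau[\fN(\tau)]/|\Aut(\tau)|$. Virtual pullback commutes with finite pushforward \cite[Theorem 4.1]{Man}. So \eqref{eq:cartesian} gives
\[\deg\phi_0^![\fN_0]=\sum_\tau\frac{k_\tau}{|\Aut(\tau)|}\deg[\cM(X,\tau,A)]^\vir.\]
Grouping the decorations of $\tau$ into orbits under $\Aut(\tau)$ yields the formula.
\end{proof}

\subsection{Algebraization}\label{subsec:algebraization}

\begin{construction}[Associated closed curve]\label{con:closed}
Choose a locally closed embedding $X\subset\bP^N$ whose coordinates $z_0,\dots,z_N$ do not vanish at any point $x_\sigma$. Consider a family in $\cP_m$. Each $f^*z_a$ is invertible on a punctured neighborhood of $p_j$, $j\in J_\partial$. So we can glue $(f^*\cO(1),f^*z_a)$ on $C^*$ with $(\cO,1)$ near these points. We obtain a line bundle $\mathcal H_a$ on $C$ with a section $\tilde z_a$.

On geometric fibers, all the $\mathcal H_a$ are isomorphic to $\bar f^*\cO(1)$. Since the genus is $0$, there is a unique isomorphism $\mathcal H_a\simeq\mathcal H_0$ which is the identity along $p_0$. We define
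\[g=[\tilde z_0:\dots:\tilde z_N]\colon C\longrightarrow\bP^N.\]
On geometric fibers $g$ equals $\bar f$, so it is a stable map. In general it does not factor through $X$.
\end{construction}

\begin{proposition}\label{prop:algebraization}
There are a proper Deligne-Mumford stack $\cP$ over $R$, a morphism $\cP\to\fN$, and a perfect obstruction theory $\phi$ for this morphism, which reduce to $\cP_m\to\fN_m$ and $\phi_m$ for every $m$. The generic fiber satisfies
\begin{equation}\label{eq:conservation}
\deg[\cP_\eta]^\vir=\sum_{\btau\in\cT(S,A)}k_\tau N_\btau.
\end{equation}
\end{proposition}

\begin{proof}
Let $\overline M$ be the stack of $n$-pointed stable maps to $\bP^N$ of genus $0$ and degree $\deg A$. Construction \ref{con:closed} gives compatible morphisms $\cP_m\to\overline M\otimes R_m$, which are proper by Proposition \ref{prop:special}. We claim that they are representable and finite.

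Since $\fN$ is finite over the ordinary fiber product, it suffices to show that a stable map has finitely many basic punctured structures of a given type $\omega$, and that these have no automorphisms. After fixing charts, such a structure is a tuple of nonzero scalars. There is one for each node, and one for each pair of a component and a divisor $D_i$ containing its image. They satisfy binomial equations at the nodes, whose exponents are the linear equations defining $\Lambda_\omega$. So the solutions form finitely many free orbits of the torus $\Lambda_\omega\otimes\Gm$, which acts by changing the chart of the base. This proves the claim.

By the Grothendieck existence theorem on $\overline M_R$ \cite[Appendix A]{AV}, the $\cP_m$ are the reductions of a stack $\cP$ which is finite over $\overline M_R$. Its universal curve is pulled back from $\overline M$. By the same theorem, the $\cV_m$ come from a vector bundle $\cV$. The stack $\fN$ is noetherian with affine stabilizers. So the existence theorem and Tannaka duality \cite[Theorem 1.1]{HR} show that the maps $\cP_m\to\fN$ come from a map $\cP\to\fN$.

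Let $\cE=(R\pi_*\cV(-p_0))^\vee$, and let $\bL$ be the truncated cotangent complex of $\cP\to\fN$. Locally, $\cP$ is defined by an ideal $\cI$ in a space smooth over $\fN$, and
\[\bL=[\cI/\cI^2\to\Omega|_\cP],\qquad \bL_m=[\cI/(\cI^2+\cI\cap\varpi^{m+1}\cO)\to\Omega|_{\cP_m}].\]
By the Artin-Rees lemma, the maps $H^i(\bL)\otimes R_m\to H^i(\bL_m)$ form an isomorphism of pro-sheaves. The same holds for $\cE$ and its restrictions to the $\cP_m$. The theorem on formal functions then gives
\[\Hom(\cE,\bL)=\varprojlim\Hom(\cE|_{\cP_m},\bL_m).\]
Here inverse limits are exact, since the cohomology groups at each level have finite length. So the $\phi_m$ come from a morphism $\phi\colon\cE\to\bL$. The cohomology sheaves of its cone in degrees $-1$ and $0$ have zero completion. They vanish because $\cP$ is proper. Thus $\phi$ is a perfect obstruction theory.

As $\fN$ is flat over $R$, the class $\phi^![\fN]$ restricts to the virtual classes of the two fibers \cite[\S4]{Man}. These have equal degrees by properness, and \eqref{eq:conservation} follows from Proposition \ref{prop:special}.
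\end{proof}

\subsection{Main comparison}\label{subsec:generic}

\begin{proposition}\label{prop:generic}
Under Assumption \ref{ass:nef}, there is an isomorphism $\cP_\eta^\an\simeq M(S,A)_y$ compatible with the obstruction theories.
\end{proposition}

\begin{proof}
\emph{Step 1: the morphism.} Every point of $\cP_\eta$ specializes to $\cP_0$. So its type is a face of a geometric type $\tau$ with $b\in\Phi(\tau)$. This face lies in the kernel of $\Phi$, because $y$ is a point of $M_{0,n}\times U$. By Lemma \ref{lem:rigidity}(3), all its vertices map to the origin. Hence, over $\cP_\eta$, the section $s_i$ has divisor $\sum_{j\in J_\infty}u_{j,i}\,p_j$. The locus of $\fN_\eta$ where this holds is an open substack of $\fN^\circ$.

Since $\cP$ is proper, $\cP_\eta^\an$ is the generic fiber of its formal completion. The generic fiber of the formal curve $C^*$ is $\bB$, so we obtain $f\colon\bB\to\widehat X_\eta$ satisfying Definition \ref{def:analytic}(1). Let $j\in J_\partial$. By Lemma \ref{lem:rigidity}(1), the component containing $p_j$ has only two other special points. Their complement has generic fiber $\bE_j$. On this complement, $s_i$ is a unit times a constant of valuation $h(v_j)_i$. So \eqref{eq:tail} is the tail condition.

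The tropicalization of a model computes $\rho\circ f$ on its skeleton \cite[\S2.1]{HY}, so $\rho\circ f|_{\Gamma^\circ}=h$. The class is $A$ by construction. A component contracted by $f$ is contracted by $g$, so it is stable. We obtain a morphism $\cP_\eta^\an\to M(S,A)_y$. It identifies the two bundles $\cV$. It also identifies the obstruction theories, since both are obtained from the differential of the universal section by duality on the curve.

\emph{Step 2: geometric points.} Let $(C,f)$ be a point of $M(S,A)_y$ over a finite extension of $k$. After a further extension, with ring of integers $R'$, there is a pointed semistable model $\fC$ of $C$ such that $f$ extends to an open formal subscheme with generic fiber $\bB$. This follows from Raynaud's theorem and semistable reduction. Since $f(\bS_j)$ reduces to the point $x_{\sigma_j}$, we can take $v_j$ to be the only vertex of the model in $\bE_j$. After contracting the unstable components on which $f$ is constant, we have a map $f\colon\fC^*\to X$ with stable special fiber.

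Give $\Spec R'$ the log structure generated by a uniformizer and by one more element, mapping to $0$, for each node of $C$. Then $\fC$ is a log curve. The divisor $f^*D_i$ extends over the points $p_j$, $j\in J_\partial$, as a multiple of the special fiber. It is supported on the special fiber and the marked points. So its local equations are units times monomials, and these define a log map $\fC\to\cA$ compatible with $y$. By the tail condition, $f$ is a section of $Z$. Its special fiber is a stable punctured map, as in the proof of Proposition \ref{prop:special}, so it has a geometric type. Its spine is $S$. Therefore $(C,f)$ comes from a point of $\cP(R')$.

Construction \ref{con:closed} also applies to analytic curves, by gluing along the $\bS_j$, and it commutes with taking generic fibers. So $\fC$ is the stable model of the map $g$ associated to $(C,f)$. Given two points of $\cP(R')$, an isomorphism between their analytic curves therefore extends uniquely to the models, and respects the divisors $f^*D_i$. It lifts uniquely to the basic log structures by the valuative criterion \cite[\S3.4]{ACGS2}, and then to $\fN$ by finiteness. Thus the morphism is an equivalence on $\bar k$-points.

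\emph{Step 3: Artinian points.} Let $\Lambda$ be a finite local $\bar k$-algebra with maximal ideal $\mathfrak m$. Let $\bar R$ be the ring of integers of $\bar k$, and put $\Lambda^\circ=\bar R+\mathfrak m=\Lambda\times_{\bar k}\bar R$. This ring is the filtered union of its finite $R$-subalgebras. Every algebraic stack $\mathfrak X$ satisfies
\[\mathfrak X(\Lambda^\circ)=\mathfrak X(\Lambda)\times_{\mathfrak X(\bar k)}\mathfrak X(\bar R).\]
In particular $\cP(\Lambda^\circ)=\cP_\eta(\Lambda)$. A point $(C,f)$ of $M(S,A)_y$ over $\Lambda$ gives a point of $\fN(\Lambda)$ through its domain, and a point of $\fN(\bar R)$ by Step 2. So it determines a point of $\fN(\Lambda^\circ)$, hence formal models of $C$ and $Z$. On a finite affine cover, $f$ is given by finitely many functions which are integral modulo $\mathfrak m$. Since $\mathfrak m\subset\Lambda^\circ$, they are integral over a large enough finite $R$-subalgebra of $\Lambda^\circ$. So $f$ comes from a unique section of $Z$ over $\Lambda^\circ$, and the morphism is an equivalence on $\Lambda$-points.

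\emph{Step 4: families.} Let $W\to M(S,A)_y$ be a family over an affinoid space. By Step 2, its bundles $\mathcal H_a$ are fiberwise isomorphic, so we obtain a map $W\to\overline M_k^\an$. Then $W''=W\times_{\overline M_k^\an}\cP_\eta^\an$ is finite over $W$. The fiber product $W'=W\times_{M(S,A)_y}\cP_\eta^\an$ is the locus in $W''$ where two maps $\bB\to\bP^N$ agree. This is a closed subspace. Locally, it is cut out by the Taylor coefficients of the equations of the diagonal, along sections meeting every component of $\bB$. So $W'\to W$ is finite. By Step 3 it is an isomorphism over every Artinian subspace of $W$, hence an isomorphism.
\end{proof}

\begin{theorem}[Main comparison]\label{thm:main}
Let $(X,D)$ satisfy Assumptions \ref{ass:CY} and \ref{ass:nef}. Let $A$ be a curve class, $S$ a generic spine, and $y$ a point over $b(S)$. After a finite extension of $k$, the stack $M(S,A)_y$ is the analytification of a proper Deligne-Mumford stack, and
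\[N(S,A)=\sum_{\btau\in\cT(S,A)}k_\tau N_\btau.\]
In particular, $N(S,A)$ depends neither on $y$ nor on the coordinates $x_{\sigma,i}$.
\end{theorem}

\begin{proof}
Combine Propositions \ref{prop:algebraization} and \ref{prop:generic}.
\end{proof}

\begin{remark}\label{rem:closed}
Suppose that $J_\partial=\emptyset$, and do not assume semi-positivity. Then $Z=X_C$. The union of the stacks $\cP_\eta$, over all spines with the given base point and contact orders, is the space $\cM_y$ of stable log maps of class $A$ with stabilized domain $C_y$ and $f(p_0)=y_0$. So $\deg[\cM_y]^\vir$ is the sum of the right sides of \eqref{eq:conservation}. By Lemma \ref{lem:rigidity}(2), every curve in $\cM_y$ has all its marked points on a single component.
\end{remark}

\section{Application to mirror algebras}\label{sec:mirror}

In this section, $X$ is either projective, or projective over a smooth affine curve with a special fiber contained in $D$. In the second case, the construction of \cite{KWY} is applied to the completion along that fiber. For integer points $P_1,P_2,Q$ of $\Sigma^\ess$, we compare the coefficients of $z^A\theta_Q$ in $\theta_{P_1}\theta_{P_2}$. We denote them by $\chi(P_1,P_2,Q,A)$ for the algebra of \cite{KWY}, and by $N^A_{P_1P_2Q}$ for the algebra of \cite{GS1}.

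\begin{corollary}\label{cor:mirror}
Let $(X,D)$ satisfy Assumptions \ref{ass:CY} and \ref{ass:nef}, the standing assumptions of \cite{KWY}, and \cite[Assumptions 1.1 or 1.2]{GS2}. Then $\chi(P_1,P_2,Q,A)=N^A_{P_1P_2Q}$ for all $P_1,P_2,Q$ and $A$.
\end{corollary}

\begin{proof}
In both algebras $\theta_0$ is the unit, so assume $P_1,P_2\neq0$. Let $\sigma$ be a maximal cone containing $Q$. By \cite[Theorems 6.1 and 6.4, Lemma 6.6]{GS2}, for a general point $x'\in\sigma$ close enough to the ray of $Q$ we have
\begin{equation}\label{eq:GS}
N^A_{P_1P_2Q}=\sum_{\btau'}k_{\tau'}N_{\btau'}.
\end{equation}
The sum is over decorated types of class $A$ and dimension $d$ with three legs, of contact orders $P_1,P_2,-Q$, such that the vertex $v$ carrying the last leg sweeps out a $d$-dimensional cone containing $x'$. The number $k_{\tau'}$ is the index of $h_v(\Lambda_{\tau'})$ in $\Lambda_\sigma$.

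On the other side, $\chi$ is defined in \cite[\S1]{KWY} using four marked points, with contact orders $P_1,P_2,0,-Q$. The last two legs share a vertex, and the last one is a boundary leg. The number $\chi$ is the virtual degree of the map recording the domain and the image of the third point. This map is proper near any base point $b=(\ell,x)$ with $\ell>0$ and with $x\in\sigma$ general and close to the ray of $Q$. Take $b$ rational and generic. The fiber of $\rho$ and of the tropicalization of $M_{0,4}$ over $b$ is an affinoid torus with Gauss point $b$. So we may compute $\chi$ over a point $y$ as in \S\ref{subsec:an}.

The proof of Proposition \ref{prop:generic}, applied to all spines with base point $b$ at once, identifies the fiber over $y$ with $\coprod_SM(S,A)_y$. (In \cite{KWY} the end also contains the residue disk of $p_0$. This makes no difference, since $p_0$ lies on the component of the trivalent vertex by Lemma \ref{lem:rigidity}(1).) By Theorem \ref{thm:main} and Remark \ref{rem:conventions},
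\begin{equation}\label{eq:chi}
\chi(P_1,P_2,Q,A)=\sum_S\sum_{\btau\in\cT(S,A)}k_\tau N_\btau.
\end{equation}

We match the nonzero terms of \eqref{eq:GS} and \eqref{eq:chi}. By Lemma \ref{lem:rigidity}(1), the bivalent vertices of the trees $G^s$ lie in finitely many cones of dimension $d-1$. Only finitely many slopes occur. Choose $x$ outside these cones, and then choose $\ell$ small. In each type $\tau$ contributing to \eqref{eq:chi}, the two trivalent vertices $v_0$ and $v$ are then joined by a single edge inside $\sigma$. Cutting this edge and discarding $v_0$ gives a type $\tau'$ as in \eqref{eq:GS}, with $x'=x+\ell Q$.

Conversely, if $N_{\btau'}\neq0$, then $v$ is trivalent by Steps 1 and 2 in the proof of Lemma \ref{lem:rigidity}. We recover $\tau$ by inserting $v_0$ on the last leg. We have $\Lambda_\tau=\Lambda_{\tau'}\oplus\bZ$ and $\Phi(\cdot,\ell)=(\ell,h_v-\ell Q)$. So $k_\tau=k_{\tau'}$. The automorphism groups agree as well.

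Finally, we use the gluing formula of \cite{Wu}, see \cite[Appendix A]{GS2}. For an edge interior to a maximal cone, consider the lattice map recording the difference between the positions of the two half-edges. If its cokernel is finite, the virtual degree is the order of this cokernel times the virtual degrees of the two pieces. Here the map is surjective, because $v_0$ moves freely in $\sigma$. The moduli space of the piece containing $v_0$ is an unobstructed reduced point. Hence $N_\btau=N_{\btau'}$.
\end{proof}

\section{Necessity of semi-positivity}\label{sec:example}

We construct a pair of dimension $4$ in \S\ref{subsec:pair}. In \S\ref{subsec:pencil} we show that one of its point-constrained moduli spaces is $\bP^1$, and in \S\ref{subsec:degree} we compute the virtual degree.

\subsection{The pair}\label{subsec:pair}
Let $Y$ be the toric $\bP^2$-bundle over $\bP^1$ with base coordinates $\xi_0,\xi_1$ of degree $(1,0)$, fiber coordinates $\eta_0,\eta_1$ of degree $(-2,1)$, and fiber coordinate $\zeta$ of degree $(0,1)$. Put
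\[s_\pm=\xi_0\eta_0\pm\xi_1\eta_1,\qquad\lambda=s_-/s_+.\]
The divisors $Y_+,Y_-,Y_\zeta$ defined by $s_+,s_-,\zeta$ are smooth, and their sum is anticanonical. Setting $s_+=\zeta=1$ identifies $Y\setminus(Y_+\cup Y_\zeta)$ with $\mathrm{SL}_2$. The intersection $Y_+\cap Y_-$ is the union of the section $B=\{\eta_0=\eta_1=0\}$ and of two disjoint lines $B_0=\{\xi_0=\eta_1=0\}$ and $B_1=\{\xi_1=\eta_0=0\}$. The normal bundle of $B$ is $\cO(-2)^2$, and $Y_\pm\cdot B=-1$.

Let $w$ be a coordinate on $\bP^1$. Blow up $Y\times\bP^1$ along $Y_-\times\{0\}$, with exceptional divisor $\Theta$. Then blow up the strict transforms of $B_0\times\bP^1$ and $B_1\times\bP^1$, with exceptional divisors $E_0,E_1$. Call the result $X$. Let $D_+,D_-,D_\zeta$ be the strict transforms of the pullbacks of $Y_+,Y_-,Y_\zeta$, let $D_1,D_\infty$ be the fibers $w=1,\infty$, and put
\[D=D_++D_-+D_\zeta+E_0+E_1+D_1+D_\infty.\]

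The divisor $D$ is snc. This needs checking only near $E_0$ and $E_1$, which are symmetric. Set $\xi_1=1$, and set either $\zeta=1$ or $\eta_0=1$. Then $s_+=2\xi_0\eta_0-s_-$, and the blowups are covered near $E_0$ by the charts
\begin{align}
s_-&=\xi_0vw,& s_+&=\xi_0(2\eta_0-vw),\label{eq:chart}\\
s_-&=v'w,\quad\xi_0=v'x,& s_+&=v'(2x\eta_0-w).\notag
\end{align}
In the first chart, $E_0,D_-,\Theta,D_+$ have equations $\xi_0,v,w,2\eta_0-vw$. In the second, $E_0$ and $D_+$ have equations $v'$ and $2x\eta_0-w$. In both, $D$ is snc. Over $w\neq0$ the construction is a product, which takes care of $w=\infty$.

The charts also show that the strata are connected. The dual complex is the join of the triangle boundary on $D_+,D_-,D_\zeta$ with the two pairs $E_0,E_1$ and $D_1,D_\infty$, so it is a $3$-sphere. Both blowups are log crepant, so $K_X+D=0$. Putting $r=w/\lambda$, we find
\[U=\{(g,r)\in\mathrm{SL}_2\times\bA^1\mid r\lambda(g)\neq1\}.\]
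This variety is affine, and contains the torus with coordinates $\xi_0,\xi_1,\lambda,w-1$. Thus $(X,D)$ satisfies all the assumptions of \cite[\S2.1]{HY} other than semi-positivity.

We take three marked points $p_0,p_1,p_2$, with contact orders
\[0,\qquad P_1=D_1^*,\qquad P_2=D_\infty^*+D_\zeta^*.\]
Since $\operatorname{Pic}(U)=0$, the components of $D$ span $\operatorname{Pic}(X)$. So there is at most one class $A$ compatible with these contact orders. It is the class of degree $0$ on $\Theta,E_0,E_1$ which has degree $1$ over $\bP^1$, and whose image in $Y$ is $[B]$ plus the class of a line in a fiber.

Choose $y_0\in U(k)$ with $\rho(y_0)$ generic, $w(y_0)\neq0$, and $\lambda_0:=\lambda(y_0)\neq\pm1$. Let $\cM$ be the space $\cM_y$ of Remark \ref{rem:closed}, over $\bar k$.

\subsection{The moduli space}\label{subsec:pencil}
Let $\Pi\subset D_+$ be the preimage of $B\times\{0\}$ in $X$. After the first blowup, this preimage is the ruled surface $\mathbb F_1$, and $D_-$ meets it along the negative section. The second center meets it transversally at two points of that section. So $\Pi$ is a blowup of $\bP^2$ at three points, two of which are infinitely near to the first. Let $H$ be the pullback of the line class, and put $\gamma=\Pi\cap D_-$ and $\epsilon_j=\Pi\cap E_j$. Then
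\begin{equation}\label{eq:surface}
\gamma^2=-3,\qquad\epsilon_j^2=-1,\qquad\Theta|_\Pi=-H,\qquad D_+|_\Pi=\gamma-H.
\end{equation}
The third equality holds because the other component of the fiber $w=0$ meets $\Pi$ in a section disjoint from $\gamma$. The fourth holds because $\lambda$ has divisor $D_-+\Theta-D_+$.

Let $l\subset Y$ be the line in a fiber which joins the image of $y_0$ to $B$. It meets $Y_+$ and $Y_-$ only at $l\cap B$. Consider the isomorphism $l\to\bP^1$ which sends $l\cap B$ to $0$, sends $l\cap Y_\zeta$ to $\infty$, and sends the image of $y_0$ to $w(y_0)$. Let $C_0\subset X$ be the strict transform of its graph. It passes through $y_0$, and has contact orders $P_1$ and $P_2$ at $w=1$ and $w=\infty$. Its only other point on $D$ is a point $q\in\Pi$, where it meets $D_+$ and $\Theta$ transversally.

The curves of class $H$ in $\Pi$ through $q$ form a pencil. All its members are smooth, except for $\gamma'+\gamma+\epsilon_0+\epsilon_1$, where $\gamma'$ is the fiber of $\Pi\to B$ through $q$.

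\begin{proposition}\label{prop:pencil}
The space $\cM$ is isomorphic to this pencil. The point corresponding to a member $T$ has underlying curve $C_0\cup_qT$.
\end{proposition}

\begin{proof}
For a log map $f\colon C\to X$, let $\psi$ be the piecewise linear function on its tropical curve given by the $D_+$-coordinate minus the $D_-$-coordinate. The associated line bundle $\cO(\psi)$ is identified by $\lambda$ with $f^*\cO(\Theta)$. If $\psi\geq0$, it has a canonical section $s_\psi$, and $s_\psi\cdot f^*s_{D_-}=f^*s_{D_+}$. Suppose moreover that $s_\psi$ generates $H^0(C,\cO(\psi))$. Evaluating at $p_0$ then gives $f^*s_\Theta=\lambda_0s_\psi$. In the chart \eqref{eq:chart}, this implies
\begin{equation}\label{eq:period}
(1+\lambda_0)\,f^*s_{D_+}=2f^*\eta_0.
\end{equation}

\emph{Step 1: points.} Let $f$ be a point of $\cM$. By Remark \ref{rem:closed}, all marked points lie on one component $C'$. The sections $\eta_0,\eta_1$ have degree $-1$ on $A$. So some component maps onto $B$, and the image cycle in $Y$ is $B+l$. Since $C'$ contains $p_2$, it maps isomorphically onto both $l$ and $\bP^1$. The rest of $C$ is a tree $T$ in a fiber $w=c$, attached at the point over $l\cap B$. Indeed, a tree attached elsewhere would be contracted.

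Suppose that $c\neq0$. Then $f(C)$ misses $\Theta$. So $\psi$ is balanced, with slope $0$ on the legs, and hence $\psi=0$. Thus \eqref{eq:period} holds. The component over $B$ meets $E_0$, while $E_0\cdot A=0$. So some component maps onto the curve $\{\xi_0=\eta_0=0,\ w=c\}$. This curve does not lie in $D_+$, which contradicts \eqref{eq:period}.

Therefore $c=0$, $C'=C_0$, and $T$ maps to $\Pi$. It has degree $0$ on $\gamma,\epsilon_0,\epsilon_1$ and degree $1$ over $B$, so its class is $H$. By stability, $T$ maps isomorphically onto a member of the pencil.

The tropical type follows from \eqref{eq:balancing}. Let $\beta$ be the length of the edge at $q$. If $T$ is smooth, its vertex is at $\beta D_+^*$, and the basic monoid is $\bN$. Such a log map exists, because $(f^*\cO(D_+),f^*s_{D_+})$ is isomorphic to $(\cO(\psi),s_\psi)$. If $T$ is singular, its three edges have a common length $\alpha$. The vertices of $\gamma'$, $\gamma$ and $\epsilon_j$ are at
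\[\beta D_+^*,\qquad\beta D_+^*+\alpha(D_+^*+D_-^*),\qquad\beta D_+^*+\alpha E_j^*,\]
and the basic monoid is $\bN^2$. In both cases, $\psi$ is $0$ on $C_0$ and $\beta$ on $T$. So $\cO(\psi)$ has degree $1$ on $C_0$, degree $-1$ on the adjacent component, and degree $0$ elsewhere. Hence $\cO(\psi)(-p_0)$ has no cohomology, and \eqref{eq:period} holds on every infinitesimal deformation.

\emph{Step 2: deformations of the underlying map.} Consider a family in $\cM$ over a local Artinian base, and let $t_\beta$ be the smoothing parameter of the node $q$. The normal bundle of $l\cup B$ in $Y$ restricts to $\cO(1)^2$ on $l$ and to $\cO(-1)\oplus\cO(-2)$ on $B$. So it has no nonzero section vanishing at $p_0$. Therefore the stabilization of $(C,p_0)\to Y$ is the constant family $l\cup B$.

If $T$ is smooth, it follows that $f^*s_{D_+}=0$ near the generic point of $T$. If $T$ is singular, then $f^*\eta_0=0$ near the generic point of $\epsilon_0$, so $f^*s_{D_+}=0$ there by \eqref{eq:period}. In both places, $f^*s_{D_+}$ is a unit times $t_\beta$. Thus $t_\beta=0$, and the family splits at $q$.

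Now $f^*s_\Theta=\lambda_0s_\psi$ vanishes on $T$, and $T$ maps to $B$. So $T$ maps to $\Pi$. In particular $w=0$ at the node, so the other component is the constant family $C_0$. Hence $T$ is a family of members of the pencil. We obtain a morphism $\cM\to\bP^1$, along which the underlying map is pulled back.

\emph{Step 3: log structures.} A basic log map to $\cA$ of the first type is determined by its domain. One of the second type is determined by its domain and two units $c_0,c_1$. These identify the smoothing parameters of the nodes $\gamma\cap\epsilon_j$ with that of $\gamma\cap\gamma'$. Rescaling $c_j$ rescales the section attached to $D_-$ on $\epsilon_j$, relative to its value on $C_0$. This section is generically nonzero on both components. So the pair $(f^*\cO(D_-),f^*s_{D_-})$ determines $c_0$ and $c_1$. The pairs $(f^*\cO(D_i),f^*s_{D_i})$ have no automorphisms, since their sections are nonzero at $p_0$.

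Hence the underlying map determines the log map, also in families, and $\cM\to\bP^1$ is a monomorphism. It is proper and dominant, so it is an isomorphism.
\end{proof}

\subsection{The virtual degree}\label{subsec:degree}

\begin{proposition}\label{prop:degree}
We have $\deg[\cM]^\vir=-1$.
\end{proposition}

\begin{proof}
The basic monoids are free, so $\fM$ is smooth along the image of $\cM$. It has two boundary divisors $\delta_\alpha,\delta_\beta$ there, and it is log \'etale over $\fM_{0,3}$. Let $T_\pi^{\log}$ be the relative log tangent bundle of the universal curve. In $K$-theory, the virtual tangent bundle of $\cM$ is
\[T^\vir=R\pi_*f^*T_X^{\log}(-p_0)-R\pi_*T_\pi^{\log}+(\cO(\delta_\alpha)-\cO)+(\cO(\delta_\beta)-\cO).\]
Since $\cM=\bP^1$ is smooth, its virtual class is the first Chern class of the obstruction line bundle \cite[Proposition 5.6]{BF}. So $\deg[\cM]^\vir=2-\deg T^\vir$.

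The universal curve is the union of $C_0\times\bP^1$ and of the blowup $\Pi'$ of $\Pi$ at $q$, glued along the exceptional section $e$. The relative canonical class $\omega$ of $\Pi'\to\bP^1$ satisfies $\omega^2=-3$ and $\omega\cdot e=1$, and we have $e^2=-1$. Thus $\deg\delta_\beta=e^2=-1$. Also $\deg\delta_\alpha=1$, since $\Pi'$ is smooth and has one singular fiber.

Let $V$ be a vector bundle on the universal curve whose restriction to $C_0\times\bP^1$ is pulled back from $C_0$. Grothendieck-Riemann-Roch gives
\[\deg R\pi_*V=\int_{\Pi'}\Bigl(\ch_2(V)-\tfrac12c_1(V)\,\omega\Bigr).\]
For $V=T_\pi^{\log}$ we have $c_1=-\omega-e$, and the degree is $-1-1=-2$.

For $V=f^*T_X^{\log}(-p_0)$ we have $c_1=0$ on $\Pi'$, so the degree is
\[\int_\Pi\ch_2(T_X^{\log})=\int_\Pi\Bigl(\ch_2(T_\Pi)+\ch_2(N_{\Pi/X})-\tfrac12\sum_iD_i^2\Bigr).\]
The first term is $(c_1^2-2c_2)/2=(6-12)/2=-3$. The second blowup is transverse to $\Pi$. So $N_{\Pi/X}$ is an extension of $\cO(\Theta)|_\Pi$ by the pullback of the line bundle $N_{B/Y_-}$, and the second term is $1/2$. By \eqref{eq:surface}, the divisors $D_+,D_-,E_0,E_1$ have squares $-2,-3,-1,-1$ on $\Pi$. The other components of $D$ miss $\Pi$. The total is $-3+\frac12+\frac72=1$.

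Therefore $\deg T^\vir=1+2+1-1=3$, and $\deg[\cM]^\vir=-1$.
\end{proof}

\begin{theorem}\label{thm:example}
For $d\geq4$, the product of $(X,D)$ with $(\bP^1,0+\infty)^{d-4}$ has the properties stated in Theorem \ref{thm:intro-example}.
\end{theorem}

\begin{proof}
The curves are constant in the additional factors, and $\cO(-p_0)$ has no cohomology. So these factors change neither $\cM$ nor its virtual class, and we may assume $d=4$.

The function $\eta_0\zeta/s_+^2$ is regular on $U$ and nonzero at $y_0$. It has order $0$ along the divisorial valuation $P_1$, and order $1$ along $P_2$. Consider a rational curve in any compactification of $U$ which meets the boundary only at two points, with contact orders $P_1$ and $P_2$. The function is regular on this curve and vanishes at the second point, so it vanishes identically. Hence no such curve passes through $y_0$. All the non-archimedean counts with these contact orders are therefore zero, for every compactification, spine and class.

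By Remark \ref{rem:closed} and Proposition \ref{prop:degree}, the sums $\sum_{\btau\in\cT(S,A)}k_\tau N_\btau$ add up to $-1$ as $S$ runs over the spines with base point $\rho(y_0)$. One of them is negative, which proves (1).

By definition \cite{GS1}, $N^A_{P_1P_20}$ is the virtual degree of the space of stable log maps with contact orders $P_1,P_2,0$ through a point of $U$. For $(X,D)$ it equals $-1$, and no other class contributes. For a semi-positive compactification it vanishes for every class, by Remark \ref{rem:closed} and Theorem \ref{thm:main}. This proves (2).
\end{proof}

\end{document}
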